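\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\HH}{\mathcal H}
\newcommand{\pd}{\partial}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ff}{\mathbf f}
\newcommand{\sa}{\mathsf a}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dis}{dist}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title[Recovery of non-smooth Lorentzian metrics]{Recovery of non-smooth Lorentzian metrics from the Dirichlet to Neumann map}
\author{Claude}
\date{Autonomous unpublished manuscript}

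\begin{document}

\begin{abstract}
We consider a wave equation in which the Lorentzian metric $g$, the one-form $\A$ and the potential $q$ are all unknown, time-dependent and non-smooth: $g$ is $C^{1,1}$, $\A$ is Lipschitz and $q$ is bounded. We prove that two such equations with a common stationary past and the same Dirichlet to Neumann map are gauge equivalent, provided that one of the two metrics is simple. No smallness is assumed, and the regularity is the same in all dimensions $1+n\geq3$. The proof is an iteration over scales. It alternates unique continuation near a light cone with an algebraic identity for the moments of the operator that intertwines the two equations.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\geq2$, let $M\subset\R^n$ be the closure of a bounded domain with smooth boundary, and set $\M=\R\times M$. Points of $\R^{1+n}$ are written $z=(t,x)$, and $e_0=(1,0,\dots,0)$. We consider a Lorentzian metric $g$, a complex one-form $\A$ and a complex function $q$ on $\R^{1+n}$ such that, for some $c_0>0$,
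\begin{equation}\label{reg}
\begin{gathered}
g\in W^{2,\infty}(\R^{1+n}),\qquad \A\in W^{1,\infty}(\R^{1+n}),\qquad q\in L^\infty(\R^{1+n}),\\
g(e_0,e_0)\leq-c_0,\qquad g(v,v)\geq c_0|v|^2\quad\text{if } dt(v)=0.
\end{gathered}
\end{equation}
For $f\in C_c^\infty(\pd\M)$, the standard energy method gives a unique finite energy solution of
\begin{equation}\label{ibvp}
\left\{\begin{array}{ll}
L_{g,\A,q}u:=-\Delta_gu+\A\nabla^gu+qu=0&\text{on }\M,\\
u=f&\text{on }\pd\M,\\
u=0&\text{for }t\ll0.
\end{array}\right.
\end{equation}
The Dirichlet to Neumann (DN) map is
$$\Lambda_{g,\A,q}f=\Big(\pd_\nu u-\frac{\A\nu}2u\Big)\Big|_{\pd\M},$$
where $\nu$ is the outward unit normal and the trace is defined by Green's formula. The Lorentzian Calder\'on problem asks whether this map determines the coefficients up to gauge. We study it with no regularity beyond \eqref{reg}.

\subsection{Main results}

The geodesic flow of a metric satisfying \eqref{reg} is well defined and locally Lipschitz. We call $g$ \emph{simple} if $M$ has an open neighborhood $\Omega$ such that every null geodesic $[0,1]\ni s\mapsto\exp_p(sv)$ with both endpoints in $\R\times\Omega$ has the following properties.
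\begin{itemize}
\item[(S1)] Up to parametrization, it is the only causal curve joining its endpoints.
\item[(S2)] Its endpoints are not conjugate, in the sense that $(p',v')\mapsto(p',\exp_{p'}v')$ is bi-Lipschitz near $(p,v)$.
\end{itemize}
For a product metric $-dt^2+g_0$, this says that the geodesics of $g_0$ between points of $\Omega$ are uniquely minimizing and have no conjugate points.

\begin{thm}\label{t1}
Let $(g_k,\A_k,q_k)$, $k=1,2$, satisfy \eqref{reg}. Suppose that the two triples coincide outside $(0,\infty)\times M$ and are independent of $t$ for $t<0$, and that $g_2$ is simple. Then
\begin{equation}\label{dn}
\Lambda_{g_1,\A_1,q_1}=\Lambda_{g_2,\A_2,q_2}
\end{equation}
implies that there are a diffeomorphism $\Phi\in C^{2,1}_{\rm loc}$ of $\R^{1+n}$ and functions $\kappa,\psi\in C^{1,1}_{\rm loc}$, with $\kappa>0$ and with $(\Phi,\kappa,\psi)=(\id,1,0)$ outside $(0,\infty)\times M$, such that
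\begin{equation}\label{concl}
\begin{gathered}
\Phi^*g_1=\kappa g_2,\qquad \Phi^*\A_1=\A_2-2\,d\psi+\frac{n-1}2\,d\log\kappa,\\
\kappa\,q_1\circ\Phi=e^{-\psi}L_{g_2,\A_2,q_2}\,e^{\psi}.
\end{gathered}
\end{equation}
\end{thm}

Conversely, \eqref{concl} implies \eqref{dn}, because $u\mapsto e^\psi u\circ\Phi$ then maps solutions to solutions and preserves their lateral Cauchy data. Without lower order terms only the diffeomorphism remains.

\begin{thm}\label{t2}
Assume the hypotheses of Theorem~\ref{t1}, with $\A_k=0$ and $q_k=0$. Then \eqref{dn} implies $\Phi^*g_1=g_2$. If both metrics have the form $-dt^2+\sum_{i,j\geq1}g_{ij}(t,x)\,dx^idx^j$, then $g_1=g_2$.
\end{thm}

The theorems apply whenever $g_2$ equals the Minkowski metric outside $(0,\infty)\times M$ and is close to it in $W^{2,\infty}$. To see this, take for $\Omega$ a ball containing $M$. The null geodesics in question stay in $\R\times\Omega$ and are almost straight, so their length is bounded. For bounded $v$ the map $(p,v)\mapsto\exp_pv-p-v$ has a small Lipschitz constant. This gives (S2), and shows that no second causal geodesic joins the endpoints. Then (S1) follows from the facts recalled in Section~\ref{direct}.

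\subsection{Previous literature}

Time-independent metrics are recovered by the Boundary Control method \cite{Bel,BK} together with Tataru's unique continuation theorem \cite{Ta}, and this remains possible for metrics of limited smoothness \cite{AKKLT}. The method extends to coefficients that are analytic in time \cite{Es}. For general time-dependent coefficients the unique continuation that it needs is false \cite{Al}.

Most results on such coefficients assume that the metric, or its conformal class, is known and smooth. One line of work reduces the problem to the light ray transform \cite{St,SY,FIKO}. Our starting point is the paper of Feizmohammadi and Kian \cite{FK}, who recover in this way a non-smooth one-form and potential on the product of an interval and a known smooth simple manifold. Alexakis, Feizmohammadi and Oksanen \cite{AFO1,AFO2} recover a potential under curvature bounds, using unique continuation in the exterior of null cones. Filippas and Oksanen \cite{FO} obtain Lipschitz stability for a potential when the domain is foliated by smooth null cones.

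Results for an unknown time-dependent metric are recent. Oksanen, Rakesh and Salo proved rigidity of the Minkowski metric in \cite{ORS1}. In \cite{ORS2}, which is the result closest to ours, they compare two smooth globally hyperbolic metrics that are Minkowskian outside a compact set. They prove uniqueness if one of them is $C^2$-close to the Minkowski metric or, more generally, has smooth eikonal solutions that provide global coordinates and satisfy a spanning condition. Their metrics are $C^\infty$, there are no lower order terms, and the proof uses the smooth amplitudes of distorted plane waves. See also \cite{CJLT} for separable wave speeds and \cite{OS} for counterexamples on non-compact domains. The elliptic problem for smooth metrics is treated in \cite{OAI,CFKU}. We know of no earlier uniqueness theorem for general non-smooth time-dependent metrics.

\subsection{Comments about our results}

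The class $C^{1,1}$ is the largest H\"older class in which geodesics are determined by their initial data, so it is the natural limit for a theorem about simple metrics; compare \cite{IK} for the geodesic ray transform. At this regularity two usual tools are lost. The transport equation of geometric optics has a merely bounded coefficient, so its solution cannot be differentiated. Solutions of the wave equation need not be Lipschitz, so they cannot serve as coordinates.

We work instead with the operator $T(t)$ that evolves Cauchy data backward by one equation and forward by the other. Suppose that, in some gauge, the equations differ only in a layer of duration $\eta$, where their principal coefficients differ by $\rho^2$ and their first order coefficients by $\rho$. We show that the boundary data force $T(t)$ to enlarge supports by at most $C\eta^{1/2}\rho$. From the moments of $T(t)$ we then construct a new gauge in which $\rho$ is replaced by $C\eta^{1/3}\rho$. For small $\eta$ the iteration converges. There is no room for a logarithmic loss in the second step, and an exact identity, Proposition~\ref{algebra}, allows us to avoid singular integrals.

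The use of the Lorentzian distance as a barrier outside a null cone comes from \cite{AFO1,AFO2}. We need no sign condition on the curvature because the vertex is close to the region where the equations agree. Short range transfer operators and their low order moments appear in the elliptic works \cite{OAI,CFKU}. The smoothing step follows Nash's scheme, with the commutator estimate of \cite{CDS}. The algebra is related to that of higher symmetries of the Laplacian \cite{Ea}.

Our results have limitations. We do not remove the simplicity of $g_2$, and we do not claim that uniqueness fails below $C^{1,1}$. For a known smooth product metric, \cite{FK} allows rougher $\A$ and $q$. The paper \cite{ORS2} needs only finitely many incident directions and does not impose the second line of \eqref{reg}.

\subsection{Outline of the paper}

Section~\ref{prelim} treats the direct problem, the DN map and changes of gauge. Section~\ref{ucsec} bounds the range of $T(t)$. Section~\ref{redsec} improves the gauge and proves Theorems~\ref{t1}--\ref{t2}. The algebraic identity used there is proved in Section~\ref{algsec}.

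\section{Preliminaries}\label{prelim}

\subsection{Direct problem}\label{direct}

We write $z\leq z'$ and $z\ll z'$ for the causal and chronological relations, and $J^\pm$ for causal futures and pasts. By \eqref{reg} the metric is globally hyperbolic. The following facts remain true for $C^{1,1}$ metrics \cite{Mi,KSSV1,KSSV2}. The relation $\leq$ is closed and $\ll$ is open. The endpoints of a causal curve that is not a reparametrized null geodesic are chronologically related. Chronologically related points are joined by a timelike geodesic.

Dividing $L_{g,\A,q}$ by $-g^{00}$, we obtain the \emph{normalized operator}
\begin{equation}\label{P}
P=a^{jk}\pd_j\pd_k+b^j\pd_j+c=\pd_t^2+B\pd_t+B_0,\qquad a=g^{-1}/g^{00},
\end{equation}
where $B,B_0$ contain only $x$-derivatives and $(a,b,c)\in W^{2,\infty}\times W^{1,\infty}\times L^\infty$. Let $\HH^s=H^s(\R^n)\times H^{s-1}(\R^n)$, and let $U(t,t')$ be the evolution operator of $Pu=0$ acting on $(u,\pd_tu)$. On bounded time intervals it is bounded on $\HH^1$, by the energy estimate. The transpose of $P$ has the same form, so by duality $U$ is bounded on $\HH^0$. The evolution operator $U^0$ of $P^0=P-c$ is also bounded on $\HH^2$, as one sees by differentiating the equation in $x$. Duhamel's formula gives
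\begin{equation}\label{UU0}
\|U(t,t')-U^0(t,t')\|_{\HH^0\to\HH^1}\leq C|t-t'|.
\end{equation}

By a \emph{solution} of $P$ we mean a finite energy solution of $Pu=0$. If its data on a spacelike Cauchy surface are supported in a compact set $K$, then it is supported in $J^+(K)\cup J^-(K)$. Since Cauchy data are arbitrary, a bounded function whose product with every solution vanishes is zero almost everywhere.

\begin{lem}\label{beam}
Let $\gamma$ be an inextendible null geodesic through $p=(t_p,x_p)$. There are solutions $u_\lambda$, with Cauchy data at time $t_p$ supported in $B(x_p,\lambda^{-1/2})$, that tend to zero in $H^1_{\rm loc}(\R^{1+n}\setminus\gamma)$ as $\lambda\to\infty$, but do not tend to zero in $H^1$ near any point of $\gamma$.
\end{lem}

\begin{proof}
Write $\gamma(t)=(t,x(t))$, and let $(-1,\xi(t))$ be proportional to the covector dual to $\dot\gamma(t)$. The functions $x(t)$ and $\xi(t)\neq0$ are $C^{1,1}$. The symbols of the vector fields
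$$Z_j=\pd_j+\xi_j(t)\pd_t,\qquad Z_{n+j}=(x^j-x^j(t))\pd_t,\qquad1\leq j\leq n,$$
vanish on the bicharacteristics over $\gamma$. Hence so does the principal symbol of $[P^0,Z_l]$, which has Lipschitz coefficients. If we express this symbol in the frame $\pd_t,Z_1,\dots,Z_n$, the coefficient of $\pd_t^2$ is therefore $O(|x-x(t)|)$. On compact sets it follows that
\begin{equation}\label{comm}
|[P^0,Z_l]u|\leq C\Big(\sum_k|\pd Z_ku|+|\pd u|\Big).
\end{equation}
Fix $0\neq\phi\in C_c^\infty(B(0,1))$ and solve $P^0u=0$ with
$$u=\lambda^{n/4-1}e^{i\lambda\xi(t_p)\cdot x}\phi\big(\lambda^{1/2}(x-x_p)\big),\qquad\pd_tu=-i\lambda u\qquad\text{at }t=t_p.$$
These data have norm comparable to $1$ in $\HH^1$, and norm $O(\lambda^{-1})$ in $\HH^0$. Since $(-1,\xi(t_p))$ is null, the equation gives $\pd_t^2u=-\lambda^2u+O_{L^2}(\lambda^{1/2})$ at $t=t_p$. Thus $\|\pd Z_ku\|_{L^2}=O(\lambda^{1/2})$ initially, and this bound persists by \eqref{comm} and the energy estimate.

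Away from $\gamma$ the $Z_k$ span the tangent space. There $u$ is $O(\lambda^{1/2})$ in $H^2_{\rm loc}$ and $O(\lambda^{-1})$ in $L^2_{\rm loc}$, so it tends to zero in $H^1_{\rm loc}$. The total energy stays bounded below and the supports are locally bounded, so the energy concentrates on $\gamma$ in every time interval. By \eqref{UU0}, replacing $P^0$ by $P$ changes $u$ by $O(\lambda^{-1})$ in energy.
\end{proof}

\subsection{Dirichlet to Neumann map}

From now on we assume the hypotheses of Theorem~\ref{t1}, including \eqref{dn}. We write $P_1,P_2$ for the two normalized operators, and use the same subscripts for causal relations.

\begin{lem}\label{transfer}
If $u_k$ is a solution of $P_k$, $k=1,2$, and $u_1=u_2$ for $t\ll0$, then $u_1=u_2$ outside $\M$.
\end{lem}

\begin{proof}
First let $P_ku_k=F\in C_c^\infty(\{t<0\}\setminus\M)$, with $u_k=0$ for $t\ll0$. Let $u^\eps$ be a mollification of $u_1$. By Friedrichs' lemma, $P_1u^\eps\to F$ in $L^2_{\rm loc}$. Define $v_k^\eps$ to be $u^\eps$ outside $\M$, and inside $\M$ to be the solution of \eqref{ibvp} for $P_k$ with boundary value $u^\eps$. The energy estimate for the Dirichlet problem gives $v_1^\eps\to u_1$ in $H^1_{\rm loc}$.

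By \eqref{dn} and causality, the normal derivatives of $v_1^\eps$ and $v_2^\eps$ have the same jump across $\pd\M$. Hence $P_1v_1^\eps=P_2v_2^\eps$ on $\R^{1+n}$. Since $P_1-P_2$ has no $\pd_t^2$ term,
$$P_2(v_2^\eps-v_1^\eps)=(P_1-P_2)v_1^\eps\longrightarrow(P_1-P_2)u_1=P_2(u_2-u_1)\quad\text{in }L^2_{\rm loc}(\R;H^{-1}).$$
So $v_2^\eps-v_1^\eps\to u_2-u_1$ in $L^2_{\rm loc}$, and $u_2-u_1$ vanishes outside $\M$.

It remains to show that the Cauchy data at $t=0$ obtained in this way are dense in $\HH^0$. Otherwise the transposed equation has a nonzero finite energy solution that vanishes on $(-\infty,0)\times(\R^n\setminus M)$. For time-independent coefficients, with $C^1$ principal part and bounded lower order terms, unique continuation holds across every timelike surface \cite{Ta}. The solution therefore vanishes for $t\ll0$, hence everywhere, which is a contradiction.
\end{proof}

\subsection{Changes of gauge}

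Let $\tilde P$ be a normalized operator. For a pair $\G=(\Phi,\psi)$, with $\Phi$ a local diffeomorphism, put $\G u=e^\psi u\circ\Phi$. Define $\tilde P_\G$ by $\tilde P_\G\G u=\omega\,\G\tilde Pu$, where $\omega$ makes the coefficient of $\pd_t^2$ equal to one. We consider only pairs for which $\Phi$ maps the slices $\{t=\text{const}\}$ to spacelike hypersurfaces, so that $\omega>0$. By the chain rule,
\begin{equation}\label{law}
\begin{aligned}
a_\G&=\omega\,(D\Phi)^{-1}(\tilde a\circ\Phi)(D\Phi)^{-T},\\
b_\G&=(D\Phi)^{-1}\big(\omega\,\tilde b\circ\Phi-a_\G^{jk}\pd_j\pd_k\Phi\big)-2a_\G\,d\psi.
\end{aligned}
\end{equation}
These formulas make sense for $\Phi\in W^{2,\infty}_{\rm loc}$ and $\psi\in W^{1,\infty}_{\rm loc}$.

\begin{lem}\label{liouville}
Let $\Phi\in W^{3,\infty}_{\rm loc}$. Bounds for $(D\Phi)^{\pm1}$ and $D^2\Phi$ in $L^\infty$, for $a_\G$ in $W^{2,\infty}$ and for $b_\G$ in $W^{1,\infty}$ imply bounds for $D^3\Phi$ in $L^\infty$ and for $d\psi$ in $W^{1,\infty}$.
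\end{lem}

\begin{proof}
Put $Y_{jk}=(D\Phi)^{-1}\pd_j\pd_kD\Phi$. Differentiating the first line of \eqref{law} twice shows that $Y_{jk}a_\G+a_\G Y_{jk}^T$ is bounded modulo multiples of $a_\G$. This linear expression in the array $D^3\Phi$ is injective. Indeed, an element of its kernel defines a homogeneous cubic conformal Killing field of a constant metric, and in dimension $1+n\geq3$ such fields have degree at most two. The injectivity is uniform by compactness, so $D^3\Phi$ is bounded. The second line of \eqref{law} then gives the bound for $d\psi$.
\end{proof}

A \emph{gauge} on $\{t<\tau\}$ is a pair $\G\in W^{3,\infty}_{\rm loc}\times W^{2,\infty}_{\rm loc}$ as above, for $\tilde P=P_1$, that is trivial, meaning equal to $(\id,0)$, for $t\ll0$ and for $|x|\gg1$. It is \emph{exact} if $(P_1)_\G=P_2$.

The map $\Phi$ of a gauge is injective. Indeed, $e_0$ is timelike, so the spatial part of $\Phi(t,\cdot)$ is a local diffeomorphism of $\R^n$. It is the identity near infinity, hence a diffeomorphism. Each slice is therefore mapped onto a spacelike graph over $\R^n$, which is a Cauchy surface. The height of the graph has a nonvanishing, hence positive, derivative in $t$. The graphs have bounded slope, so we also get
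\begin{equation}\label{height}
|t\circ\Phi-t|\leq C.
\end{equation}

\begin{lem}\label{exact}
Let $\G=(\Phi,\psi)$ be an exact gauge on $\{t<\tau\}$, with $0\leq\tau<\infty$.
\begin{itemize}
\item[(i)] It is the only one, and it is trivial outside $(0,\infty)\times M$.
\item[(ii)] $\Phi-\id\in W^{3,\infty}(\{t<\tau\})$ and $\psi\in W^{2,\infty}(\{t<\tau\})$.
\item[(iii)] If $t(z)<\tau$, $z'\notin\M$ and $\Phi(z)\leq_1z'$, then $z\leq_2z'$.
\end{itemize}
\end{lem}

\begin{proof}
For $u_1,u_2$ as in Lemma~\ref{transfer}, uniqueness in the Cauchy problem gives $\G u_1=u_2$.

(i) Suppose that $\G u=\G'u$ on $(-\infty,\tau)\times O$ for all solutions $u$ of $P_1$, where $O$ is open and $\G'=(\Phi',\psi')$ is a gauge. By Lemma~\ref{beam}, for $z$ in this set every null geodesic through $\Phi(z)$ passes through $\Phi'(z)$. These two points are thus either equal or at least a fixed distance apart. They are equal for $t\ll0$, hence always. It follows that $e^\psi=e^{\psi'}$, and $\psi=\psi'$ by continuity. Apply this to two exact gauges with $O=\R^n$, and to $\G$ and the trivial gauge with $O=\R^n\setminus M$. Note also that the trivial gauge is exact on $\{t<0\}$.

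(ii) Let $\mathcal F_k^{t,t'}$ transport null covectors of $g_k$ from time $t'$ to time $t$ along the Hamiltonian flow. It is locally Lipschitz in all its arguments, and on bounded time intervals it changes lengths by a bounded factor. Since $\Phi$ is conformal and is the identity for $t<0$, every $g_2$-null covector $\zeta$ at $z$ satisfies
$$\big(\Phi(z),D\Phi(z)^{-T}\zeta\big)=\mathcal F_1^{t(\Phi(z)),-1}\mathcal F_2^{-1,t(z)}(z,\zeta).$$
Each null cone contains a uniformly independent basis that is Lipschitz in the base point. With \eqref{height}, the formula first bounds $(D\Phi)^{\pm1}$. Its right side is then Lipschitz, which bounds $D^2\Phi$. Now use Lemma~\ref{liouville}.

(iii) After moving $z'$ in the direction $-e_0$, we may assume that it lies on $\pd J_1^+(\Phi(z))$, hence on a null geodesic through $\Phi(z)$. Take for $u_1$ the solutions of Lemma~\ref{beam} with $p=\Phi(z)$. The Cauchy data of $u_2=\G u_1$ at time $t(z)$ have supports shrinking to $z$. By Lemma~\ref{transfer}, $u_2$ does not tend to zero near $z'$. Hence $z\leq_2z'$ or $z'\leq_2z$. In the second case $z'=\Phi(z')\leq_1\Phi(z)\leq_1z'$, so $z'=z$.
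\end{proof}

\subsection{Smooth approximation of gauges}

From here on $P=P_2$ and $g=g_2$, and $a,b,c$ are the coefficients of $P$. We say that a normalized operator $P'$ has \emph{defect at most $\rho$} if
\begin{equation}\label{defect}
|a'-a|\leq\rho^2,\qquad|b'-b|\leq\rho
\end{equation}
on its domain. A subscript $\rho$ denotes convolution with a smooth, even, nonnegative mollifier supported in the ball of radius $\rho$.

\begin{lem}\label{smooth}
Let $\tilde P$ be a normalized operator on $\{t<\tau_1\}$ and let $\tau_0<\tau_1$. There are $\eps_0>0$ and $N\geq1$ with the following property. Let $\G=(\Phi,\psi)$ be defined on $\{t<\tau\}$, $\tau\leq\tau_0$, with
$$\|\Phi-\id\|_{W^{2,\infty}}+\|\psi\|_{W^{1,\infty}}\leq\eps_0,$$
and let $\tilde P_\G$ have defect at most $\rho\leq1$. Then on $\{t<\tau-\rho\}$ the operator $\tilde P_{(\Phi_\rho,\psi_\rho)}$ has defect at most $N\rho$, and
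$$\|\Phi_\rho-\id\|_{W^{3,\infty}}+\|\psi_\rho\|_{W^{2,\infty}}\leq N.$$
\end{lem}

\begin{proof}
Put $W=(z,\Phi,D\Phi)$, which is Lipschitz, and $V=(D^2\Phi,d\psi)$, which is bounded. By \eqref{law}, for small $\eps_0$ we have $a_\G-a=H(W)$ and $b_\G-b=I(W,V)$. Here $H\in W^{2,\infty}$, and $I$ is affine in $V$ with coefficients Lipschitz in $W$. We claim that
\begin{align*}
|\pd^j(H(W_\rho)-H(W)_\rho)|&\leq C\rho^{2-j},\qquad j=0,1,2,\\
|\pd^j(I(W_\rho,V_\rho)-I(W,V)_\rho)|&\leq C\rho^{1-j},\qquad j=0,1.
\end{align*}
Work within distance $2\rho$ of a point $z_0$, and let $W_0=W(z_0)$. Convolution commutes with affine maps. We may therefore subtract from $H$ its first order Taylor polynomial at $W_0$, and subtract $I(W_0,V)$ from $I$. After this, $H=O(\rho^2)$, $H'=O(\rho)$, and the coefficients of $I$ are $O(\rho)$. Each of the four terms now obeys the stated bound separately, because $\pd W_\rho=O(1)$ and $\pd^2W_\rho,\,\pd V_\rho=O(\rho^{-1})$.

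By \eqref{defect}, the original $H(W)_\rho$ and $I(W,V)_\rho$ obey the same bounds. Hence so do $H(W_\rho)$ and $I(W_\rho,V_\rho)$. The case $j=0$ bounds the new defect, and the other cases allow us to apply Lemma~\ref{liouville}.
\end{proof}

\section{Unique continuation near the light cone}\label{ucsec}

\subsection{The Lorentzian distance}

\begin{lem}\label{sigma}
Let $\mathcal K\subset\R\times\Omega$ be compact. There are $\eps_1>0$ and a continuous function $\sigma$ near $\mathcal K\times\mathcal K$ with the following properties.
\begin{itemize}
\item[(i)] $\sigma<0$ exactly on chronologically related pairs, and $\sigma\leq0$ exactly on causally related pairs.
\item[(ii)] Where $|\sigma|<\eps_1$ we have $\sigma(p,z)=g(v,v)$, with $z=\exp_pv$ and $|v|\simeq|z-p|$. There $\sigma$ is $C^{1,1}$, $\nabla_p\sigma=-2v$ and $\nabla_z\sigma=2Z$, where $Z$ is the final velocity of the geodesic.
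\item[(iii)] For each $p$, almost every $z$ with $|\sigma|<\eps_1$, and every null vector $w$ at $z$ with $dt(w)=1$,
\begin{equation}\label{hess}
|\nabla_z^2\sigma(w,w)|\leq C\big(|\sigma|+|d_z\sigma(w)|\big).
\end{equation}
\end{itemize}
\end{lem}

\begin{proof}
Enlarge $\mathcal K$ slightly. The set of $(p,v)$ with $g(v,v)=0$ and $p,\exp_pv\in\mathcal K$ is compact. The map $(p,v)\mapsto(p,\exp_pv)$ is injective on it by (S1). It is locally bi-Lipschitz by (S2), which is automatic at $v=0$. So it has a Lipschitz inverse on a neighborhood of the image $\mathcal C$ of this set. On that neighborhood put $\sigma=g(v,v)$. This is the energy of the geodesic, so the first variation formula gives the two gradients, and they are Lipschitz.

By (S1), $\mathcal C$ consists of the pairs that are causally but not chronologically related. Pairs with $\sigma<0$ are chronologically related. Suppose that a pair near $\mathcal C$ has $\sigma>0$ and $p\leq z$. Moving $z$ slightly in the direction $e_0$ gives a pair in $\mathcal C$ that is chronologically related, which is impossible. This proves (i) near $\mathcal C$. Away from $\mathcal C$ we glue $\sigma$, by a cutoff, to $-1$ on related pairs and to $1$ on unrelated pairs. Then (i) and (ii) hold for small $\eps_1$.

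For (iii), put $\mathcal E=\frac12\nabla_z^2\sigma-g$. Differentiating $g(Z,Z)=\sigma$ gives $\mathcal E(Z,\cdot)=0$. We claim that $|\mathcal E|\leq C|Z|^2$, which needs proof only for small $v$. Suppose first that $g$ is smooth, and let $J$ be a Jacobi field along the geodesic with $J(0)=0$. In a parallel frame,
$$\nabla_{J(1)}Z-J(1)=J'(1)-J(1)=\int_0^1sJ''(s)\,ds=O(|v|^2|J(1)|).$$
The constant, and the size of the normal neighborhood, depend only on the bounds in \eqref{reg}. For general $g$ we mollify the metric. The corresponding functions $\sigma$ converge in $C^1$ and their Hessians converge weakly, so the claim follows.

Now write $Z=sw+Y$ with $dt(Y)=0$. Then
$$c_0|Y|^2\leq g(Y,Y)=\sigma-s\,d_z\sigma(w),\qquad s^2\mathcal E(w,w)=\mathcal E(Y,Y).$$
If $|s|>|Y|$, the second identity and $|Z|\leq C|s|$ give $|\mathcal E(w,w)|\leq C|Y|^2$. Otherwise $|Z|\leq C|Y|$, and the same bound follows directly from the claim. Since $g(w,w)=0$, this proves \eqref{hess}.
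\end{proof}

We use H\"ormander's theorem \cite[Theorem 28.3.4]{Ho}, which for our operators reads as follows. Let $f$ be smooth, with $df(z_*)\neq0$ and $\nabla^2f(w,w)>0$ for all nonzero null vectors $w$ at $z_*$ such that $df(w)=0$. If $u\in H^1$ satisfies $Pu=0$ near $z_*$ and vanishes where $f>f(z_*)$, then $u=0$ near $z_*$. We need a version with a less regular $f$.

\begin{lem}\label{uc}
Let $f$ be $C^{1,1}$ near $z_*$, with $df(z_*)\neq0$. Suppose that for some $\eps>0$ we have $\nabla^2f(w,w)\geq\eps$ at almost every nearby point, for all null $w$ with $dt(w)=1$ and $|df(w)|\leq\eps$. If a solution $u$ of $P$ vanishes near $z_*$ where $f>f(z_*)$, then $z_*\notin\supp u$.
\end{lem}

\begin{proof}
Suppose that $z_*\in\supp u$. The Hessian of $f$ is bounded and $df$ is continuous. Hence $\nabla^2f(w,w)\geq\eps/2$ almost everywhere near $z_*$, for all constant vectors $w$ close to the normalized null vectors in $\ker df(z_*)$. For small $\eps'>0$, the function $f-\eps'|z-z_*|^2$ and its fine mollifications satisfy the same inequality with $\eps/4$. The restrictions of these mollifications to $\supp u$ have local maxima at points tending to $z_*$. At such a point H\"ormander's theorem gives a contradiction.
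\end{proof}

\subsection{The range of the transfer operator}\label{setting}

Fix $t_0\geq0$ and put
$$Q_\ell=\{(t,x)\,|\,t\geq t_0-\ell,\ \dis(x,M)\leq\ell\}.$$
In this subsection and in Section~\ref{improvesec} we make the following assumption.
\begin{itemize}
\item[(H)] We have $0\leq\ell\leq\eta$, $t_0<\tau\leq t_0+\eta$ and $0<\rho\leq C_0\eta$. The pair $\G=(\Phi,\psi)$ is a gauge on $\{t<\tau\}$ that is exact for $t<t_0-\ell$ and trivial for $\dis(x,M)>\ell$. The operator $P'=(P_1)_\G$ has defect at most $\rho$, and its coefficients are bounded by $C_0$ in $W^{2,\infty}\times W^{1,\infty}\times L^\infty$.
\end{itemize}
Constants may depend on $P$, $M$, $\Omega$, $t_0$ and $C_0$, and $\eta$ is small in terms of these. Primes refer to $P'$. For $t<\tau$ define
$$T(t)=U(t,t_0-\ell)\,U'(t_0-\ell,t),\qquad S(t)=T(t)-I.$$
We say that an operator has \emph{range at most $r$} if it enlarges supports by at most the distance $r$.

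\begin{prop}\label{range}
Under \textup{(H)}, the operator $S(t)$ has range at most $C\eta^{1/2}\rho$. Moreover $(S(t)\ff)(x)=0$ for $(t,x)\notin Q_\ell$.
\end{prop}

\begin{proof}
Let $u'$ be a solution of $P'$. Let $u$ and $u_1$ be the global solutions of $P$ and $P_1$ that equal $u'$ for $t\ll0$. Then $u'=\G u_1$, we have $u=u'$ for $t\leq t_0-\ell$, and $T(t)$ maps the Cauchy data of $u'$ to those of $u$. The second assertion thus follows from Lemma~\ref{transfer}.

For the first, a partition of unity lets us assume that $u'$ has Cauchy data supported in $\mathcal B=\{t_p\}\times\overline{B(x_p,\rho^2)}$. We may also assume $t_p\geq t_0-\ell$ and $\dis(x_p,M)\leq C\eta$, since otherwise $u=u'$ up to time $t_p$. In this proof we shift time so that $t_p=0$. Then $\G$ is exact for $t<-2\eta$. Put
$$p_s=(-s,x_p),\qquad\Sigma=\supp u\cap\{t\geq-3\eta\},$$
and fix a compact neighborhood $M'\subset\Omega$ of $M$.

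\smallskip
\emph{Step 1: what the data say about $\Sigma$.} We claim that, with $s_0=C\rho^2$ and $s_1=C\eta$,
\begin{align}
\Sigma\cap\{t=-3\eta\}&\subset J^-(p_{-s_0}),\label{F1}\\
\Sigma&\subset J^+(p_{s_1}),\label{F2}\\
\Sigma\cap(\R\times\pd M')&\subset J^+(p_{s_0}).\label{F3}
\end{align}
Let $\gamma(t)$, $-4\eta\leq t_1\leq t\leq0$, be a causal curve for one of $P,P'$, parametrized by time. For a large constant $C_1$, the curve $\gamma(t)+C_1\rho^2(t-t_1)e_0$ is timelike for the other operator wherever that is defined. Indeed, the displacement is at most $\rho^2$ for small $\eta$, so the coefficients along the two curves differ by $O(\rho^2)$, while $e_0$ is uniformly timelike. Consequently, within $\{t\geq-4\eta\}$,
\begin{equation}\label{cones}
J^-(p_{s_0})\subset J'^-(p')\subset J^-(p_{-s_0})\qquad\text{for all }p'\in\mathcal B.
\end{equation}
This gives \eqref{F1}, and \eqref{F2} follows by finite speed of propagation.

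Let $z'\in\Sigma\cap(\R\times\pd M')$. By Lemma~\ref{transfer}, $z'\in\supp u_1$, so $z'$ lies in $J_1^+(\Phi(\mathcal B))$ or in $J_1^-(\Phi(\mathcal B))=\Phi(J'^-(\mathcal B))$. The second case is impossible, because $\Phi$ is the identity over $\pd M'$ and $J'^-(\mathcal B)\cap\{t\geq-3\eta\}$ has diameter $O(\eta)$. By \eqref{cones} and Lemma~\ref{exact}(iii),
\begin{equation}\label{allpast}
z\leq z'\qquad\text{for all }z\in J^-(p_{s_0})\text{ with }-4\eta<t(z)<-2\eta.
\end{equation}
Let $s\geq s_0$ be minimal with $p_s\leq z'$. Then $s\leq2\eta$. If $s>s_0$, a null geodesic joins $p_s$ to $z'$. Extend it backward to a point $z$ with $t(z)=-3\eta$. Since $z\ll p_{s_0}$, we can apply \eqref{allpast} to a point slightly above $z$. This gives $z\ll z'$, contradicting (S1). Hence $s=s_0$, which is \eqref{F3}.

\smallskip
\emph{Step 2: a family of barriers.} Choose $T_1$ so large that $\{T_1\}\times M'\subset J^+(p_0)$, and put $\mathcal R=[-3\eta,T_1]\times M'$. For $2s_0\leq s\leq2s_1$ and $z\in\mathcal R$ define
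$$f_s(z)=\sigma(p_s,z)-s\eta\,\phi(t),\qquad\phi(t)=N_1(3-\cosh\lambda t).$$
The constants $N_1,\lambda\geq1$ are fixed below, independently of $\eta$. Note that $\phi\geq N_1$ for $|t|\leq1/\lambda$.

For small $\eta$ we have
\begin{equation}\label{inside}
f_s<0\qquad\text{on }\mathcal R\cap J^+(p_{s/2}).
\end{equation}
For $t\leq1/\lambda$ this holds because $\sigma<0$. Let $t\geq1/\lambda$ and $s/2\leq s'\leq s$. As long as $\sigma(p_{s'},z)>-\eps_1$, Lemma~\ref{sigma} gives $\pd_{s'}\sigma(p_{s'},z)=2g(v,e_0)\leq-1/(C\lambda)$. Hence $\sigma(p_s,z)\leq-s/(C\lambda)$, which implies \eqref{inside}.

By \eqref{F2} and \eqref{inside}, $f_{2s_1}<0$ on $\Sigma\cap\mathcal R$. By \eqref{F3} and \eqref{inside}, every $f_s$ is negative where $\Sigma$ meets the top or the side of $\mathcal R$. On the bottom, \eqref{F1} and $|\nabla_p\sigma|\leq C|z-p|$ give
$$\sigma(p_s,z)\leq\sigma(p_{-s_0},z)+C\eta(s+s_0)\leq C_2\eta s\qquad\text{for }z\in\Sigma.$$
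We take $N_1>C_2$. Then $f_s<0$ on $\Sigma\cap\pd\mathcal R$ for all $s$.

\smallskip
\emph{Step 3: sliding the barrier.} Suppose that some $f_s$ is not negative on $\Sigma\cap\mathcal R$, and take the largest such $s$. Then $f_s\leq0$ on $\Sigma\cap\mathcal R$, with equality at an interior point $z_*$ of $\mathcal R$. At this point $\sigma=s\eta\phi$, so $|\sigma|<\eps_1$.

We have $df_s(z_*)\neq0$. Otherwise $|z_*-p_s|\leq Cs\eta$, which gives both $|\sigma|\leq Cs^2\eta^2$ and $\phi\geq1$. This contradicts $\sigma=s\eta\phi$.

For a null vector $w$ with $dt(w)=1$, estimate \eqref{hess} gives, almost everywhere near $z_*$,
$$\nabla^2f_s(w,w)\geq s\eta\big(-\phi''-C|\phi|-C|\phi'|\big)-C|f_s|-C|df_s(w)|,$$
with $C$ independent of $\lambda$ and $N_1$. The bracket is at least $N_1(\lambda^2-4C-C\lambda)\cosh\lambda t$, and we fix $\lambda$ to make this positive. Lemma~\ref{uc} now gives $z_*\notin\supp u$, a contradiction.

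Thus $f_{2s_0}<0$ on $\Sigma\cap\mathcal R$. Let $z=(0,x)\in\Sigma$. By \eqref{F2}, $|z-p_{2s_0}|\leq C\eta$. Since $v=z-p_{2s_0}+O(|z-p_{2s_0}|^2)$, we obtain
$$\tfrac12c_0|x-x_p|^2-Cs_0^2\leq\sigma(p_{2s_0},z)\leq Cs_0\eta.$$
Hence $|x-x_p|\leq C\eta^{1/2}\rho$.
\end{proof}

\section{Reduction to the moment equations and the proof of uniqueness}\label{redsec}

\subsection{The moment equations}

Let $\sa(\xi,\xi)=\sa^{jk}\xi_j\xi_k$ be a real nondegenerate quadratic form in $1+n$ variables, with inverse matrix $(\sa_{jk})$. A homogeneous polynomial $K(\xi)$ is \emph{harmonic} if $\sa_{jk}\pd_{\xi_j}\pd_{\xi_k}K=0$. Every homogeneous polynomial $K$ is congruent modulo $\sa(\xi,\xi)$ to a unique harmonic one, denoted by $\Pi K$. On harmonic polynomials whose coefficients are smooth functions of $z$, define
$$\Box=\sa^{jk}\pd_{z^j}\pd_{z^k},\qquad\delta=\sum_j\pd_{z^j}\pd_{\xi_j},\qquad\mu K=\Pi\big(\sa(\xi,\pd_z)K\big).$$
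Thus $\delta$ lowers the degree by one and $\mu$ raises it by one. A polynomial of degree one is a vector field, and on these $\mu$ is the conformal Killing operator.

\begin{prop}\label{algebra}
Let $m\in\{1,2\}$. There are real numbers $\alpha_j,\beta_j$, depending only on $n$ and $m$, with
$$\alpha_m=\beta_{m-1}=1,\qquad|\alpha_j|\leq\frac1{(j-m)!},\qquad|\beta_j|\leq\frac1{(j-m+1)!},$$
that have the following property. Let $K_j(z,\xi)$ be harmonic of degree $j$, and put $F_j=2\mu K_{j-1}+\Box K_j$. Then for every $J\geq m$,
\begin{equation}\label{identity}
\sum_{j=m}^J\alpha_j\delta^{j-m}F_j=2\mu\sum_{j=m-1}^{J-1}\beta_j\delta^{j-m+1}K_j+\alpha_J\Box\delta^{J-m}K_J.
\end{equation}
\end{prop}

The proof is given in Section~\ref{algsec}.

\subsection{Improvement of the gauge}\label{improvesec}

\begin{prop}\label{improve}
Assume \textup{(H)} and put $r=\eta^{1/3}\rho$. On $\{t<\tau-r^{4/5}\}$ there are a real vector field $X$ and a function $\chi$, supported in $Q_{\ell+r^{4/5}}$, with
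\begin{equation}\label{Xbound}
|\pd^jX|\leq C\eta^{1/3}r^{2-j}\quad(j\leq2),\qquad|\pd^j\chi|\leq C\eta^{1/3}r^{1-j}\quad(j\leq1),
\end{equation}
such that $P'_{(\id+X,\chi)}$ has defect at most $Cr$.
\end{prop}

\begin{proof}
\emph{Step 1: the size of $S(t)$.} Apply Duhamel's formula to $P^0$ and $P'^0$, and then \eqref{UU0} to both operators. With \eqref{defect} this gives
\begin{equation}\label{Sglobal}
\|S(t)\ff\|_{\HH^1}\leq C\eta\big(\rho^2\|\ff\|_{\HH^2}+\rho\|\ff\|_{\HH^1}+\|\ff\|_{\HH^0}\big).
\end{equation}
Let $\ff=(f_0,f_1)$ be supported in a ball of radius $3r$, with $\int f_1=0$. Poincar\'e's inequality gives $\|\ff\|_{\HH^0}\leq Cr\|\ff\|_{\HH^1}\leq Cr^2\|\ff\|_{\HH^2}$. The right side of \eqref{Sglobal} is then at most $C\eta^{1/3}r^2\|\ff\|_{\HH^2}$. Also, $S(t)$ is uniformly bounded on $\HH^1$.

For the rest of the proof we use $z/r$ as the variable and multiply the operators by $r^2$, keeping the same letters. Put $h=a'-a$ and $\mathbf b=b'-b$. For both operators we now have
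\begin{equation}\label{slow}
|h|+|\pd a|+|b|\leq Cr,\qquad|\pd^2a|+|\pd b|+|c|\leq Cr^2.
\end{equation}
By Proposition~\ref{range}, $S(t)$ has range at most $1$. To compute $S(t)\ff$ on $B(x,1)$ we may therefore change $\ff$ outside $B(x,2)$ so that it is supported in $B(x,3)$ and $\int f_1=0$. The result is supported in $B(x,4)$, where Poincar\'e's inequality applies again. Hence
\begin{equation}\label{Slocal}
\|S(t)\ff\|_{\HH^1(B(x,1))}\leq C\min\big\{\eta^{1/3}r\|\ff\|_{\HH^2(B(x,3))},\ \|\ff\|_{\HH^1(B(x,3))}\big\}.
\end{equation}

\smallskip
\emph{Step 2: the equation for $S(t)$.} Let $f$ be smooth and $\ff=(f,\pd_tf)$. No decay is needed, since the range is finite. Write
$$\mathbf P(u_0,u_1)=(\pd_tu_0-u_1,\ \pd_tu_1+Bu_1+B_0u_0)$$
for the system associated with \eqref{P}. Then $\mathbf P\ff=(0,Pf)$, and Duhamel's formula gives $\mathbf P(T\ff)=T(0,P'f)$. Subtracting, and eliminating the second component of $S\ff$, we find
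\begin{equation}\label{intertwine}
P(S\ff)_0=(P'-P)f+v_1+(\pd_t+B)v_0,\qquad(v_0,v_1)=S(0,P'f).
\end{equation}

Take $f=e^{z\cdot\xi}$ with $\xi\in\C^{1+n}$. Let $\vartheta(t)$ be a cutoff equal to $1$ for $t\leq\tau/r-2$ and to $0$ for $t\geq\tau/r-1$. Put
$$k(z,\xi)=\vartheta(t)\,e^{-z\cdot\xi}(S\ff)_0(z).$$
This function is entire in $\xi$ and supported in $r^{-1}Q_\ell$. By \eqref{Slocal}, its $L^2$ norm on every unit ball is at most $C\eta^{1/3}re^{C|\xi|}$.

Fix $z_0$ with $t(z_0)<\tau/r-r^{-1/5}$, and let $\sa=a(z_0)$. By a \emph{remainder} we mean a sum $\sum_{|\nu|\leq2}\pd_z^\nu R_\nu$, with $R_\nu$ entire in $\xi$ and
$$\|R_\nu(\cdot,\xi)\|_{L^2(B(z,1))}\leq Cr^2(1+|z-z_0|)^{10}e^{C|\xi|}\qquad\text{for all }z.$$
Let $h_1$ be the first order Taylor polynomial of $h$ at $z_0$. We claim that
\begin{equation}\label{keq}
\big(\Box+2\sa(\xi,\pd_z)\big)k=h_1(\xi,\xi)+\mathbf b(z_0)\cdot\xi+\sa(\xi,\xi)\,\tilde k+R,
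\end{equation}
where $R$ and $r^2\tilde k$ are remainders. To see this, multiply \eqref{intertwine} by $\vartheta e^{-z\cdot\xi}$ and examine the terms.
\begin{itemize}
\item Where $\vartheta\neq1$ we have $(1+|z-z_0|)^{10}\geq r^{-2}/C$. All errors caused by the cutoff are therefore remainders.
\item On the left we replace $P$ by $\Box$. By \eqref{slow} and the bound for $k$, the error is a remainder once the derivatives are moved outside the coefficients.
\item By \eqref{slow}, $e^{-z\cdot\xi}(P'-P)f$ equals $h_1(\xi,\xi)+\mathbf b(z_0)\cdot\xi$ up to a remainder.
\item We have $P'f=\sa(\xi,\xi)f+\big((a'-\sa)(\xi,\xi)+b'\cdot\xi\big)f+c'f$. The first term contributes to $\tilde k$. The coefficients of the second are $O(r(1+|z-z_0|))$, with gradient $O(r)$, so it gives a remainder by the first bound in \eqref{Slocal}. The third gives a remainder by the second bound.
\end{itemize}

\smallskip
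\emph{Step 3: the moments.} Convolve \eqref{keq} in $z$ with $G=\pi^{-(n+1)/2}e^{-|z|^2}$. This preserves affine functions, and $|\pd^\nu G|\leq C^{1+|\nu|}\sqrt{\nu!}\,e^{-|z|^2/2}$. Expand in homogeneous polynomials in $\xi$ and apply $\Pi$, which removes $\tilde k$. Let $K_j$ and $E_j$ be the terms of degree $j$ obtained from $k$ and $R$. With $F_j=2\mu K_{j-1}+\Box K_j$ we get
\begin{equation}\label{moments}
F_1=\mathbf b(z_0)\cdot\xi+E_1,\qquad F_2=\Pi h_1+E_2,\qquad F_j=E_j\quad(j\geq3).
\end{equation}

We measure polynomials by their supremum over the complex unit ball. In degree $j$ the norm of $\Pi$ is at most $C^j$. Indeed, after a complex linear change of variables $\Pi$ is an orthogonal projection in $L^2(S^n)$, and the two norms are equivalent up to a factor $C^j$. Cauchy's estimate on $|\xi|=j$ therefore gives
\begin{equation}\label{growth}
\begin{aligned}
|\pd_z^\nu K_j(z)|&\leq C^{1+j+|\nu|}\frac{\sqrt{\nu!}}{j!}\,\eta^{1/3}r\,e^{-\dis(z,r^{-1}Q_\ell)^2/4},\\
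|\pd_z^\nu E_j(z_0)|&\leq C^{1+j+|\nu|}\frac{\sqrt{\nu!}}{j!}\,r^2.
\end{aligned}
\end{equation}
Consider the $j$th term of one of the sums in \eqref{identity}. Its coefficient is $O(C^j/j!)$, the $\xi$-derivatives cost $C^jj!$, and \eqref{growth} contributes $C^j/\sqrt{j!}$. Both series thus converge, together with all their derivatives, and the last term in \eqref{identity} tends to zero.

Take $m=2$ and define the vector field
$$X^\sa=\operatorname{Re}\sum_{j\geq1}\beta_j\delta^{j-1}K_j.$$
Since $h$ and $\mu$ are real, \eqref{identity}, \eqref{moments} and \eqref{growth} give
\begin{equation}\label{heq}
\pd_z^\nu\big(\Pi h_1-2\mu X^\sa\big)(z_0)=O(r^2),\qquad|\nu|\leq1.
\end{equation}
Next replace $K_1$ by $K_1-X^\sa$. This replaces $F_1$ by $F_1-\Box X^\sa$ and $F_2$ by $F_2-2\mu X^\sa$. By \eqref{heq}, the latter and its first derivatives are $O(r^2)$ at $z_0$. Apply \eqref{identity} with $m=1$ to the modified sequence, and let $\chi^\sa$ be the sum of the series on the right. We obtain
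\begin{equation}\label{beq}
\mathbf b(z_0)\cdot\xi=\big(\Box X^\sa+2\mu\chi^\sa\big)(z_0)+O(r^2).
\end{equation}

\smallskip
\emph{Step 4: the new gauge.} The function $k$ does not depend on $z_0$. So $X^\sa(z)$ and $\chi^\sa(z)$ are defined for all $z$ and all $\sa$ near the range of $a$, and they depend on $\sa$ only through $\Pi$. The projection is holomorphic in $\sa$, with the same bound for nearby complex forms. Consequently $X^\sa$, $\chi^\sa$, and any fixed number of their derivatives in $(z,\sa)$, are
$$O\big(\eta^{1/3}r\,e^{-\dis(z,r^{-1}Q_\ell)^2/4}\big).$$

Put $X(z)=X^{a(z)}(z)$ and $\chi(z)=\chi^{a(z)}(z)$. By \eqref{slow}, the terms of $\pd X$, $\pd^2X$ and $\pd\chi$ in which a derivative falls on $a$ are $O(r^2)$. The Gaussian factor lets us cut off $X$ and $\chi$ at distance $r^{-1/5}$ from $r^{-1}Q_\ell$, with errors $O(r^2)$. Since $z_0$ was arbitrary, \eqref{heq} and \eqref{beq} become
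$$h-(DX)a-a(DX)^T=\theta a+O(r^2),\qquad\mathbf b-a^{jk}\pd_j\pd_kX-2a\,d\chi=O(r^2),$$
almost everywhere, with a scalar function $\theta=O(r)$.

Insert $(\id+X,\chi)$ in \eqref{law}. By \eqref{slow}, the new principal part before normalization is $(1+\theta)a+O(r^2)$. Since $a^{00}=1$, after normalization it is $a+O(r^2)$, and $\omega=1+O(r)$. The new first order coefficient is
$$b'-a^{jk}\pd_j\pd_kX-2a\,d\chi+O(r^2)=b+O(r^2).$$
In the original variables the vector field is $rX(z/r)$ and the function is $\chi(z/r)$. They satisfy \eqref{Xbound}, and the defect is at most $Cr$.
\end{proof}

\subsection{Proof of Theorem~\ref{t1}}

The trivial gauge is exact on $\{t<0\}$. By Lemma~\ref{exact}(i), exact gauges agree on their common domain, so there is a maximal $t_0\in[0,\infty]$ with an exact gauge $\G_*$ on $\{t<t_0\}$. Suppose that $t_0<\infty$.

By Lemma~\ref{exact}(ii), a higher order reflection in $t$ extends $\G_*$ to a gauge on a slightly larger half-space that is trivial outside $\M$. The operator $\tilde P=(P_1)_{\G_*}$ has coefficients in $W^{2,\infty}\times W^{1,\infty}\times L^\infty$ and equals $P$ outside $Q_0$. On $\{t<t_0+\eta\}$ it therefore has defect at most $\rho_0=C\eta$. Let $\eps_0$ and $N$ be given by Lemma~\ref{smooth} for $\tilde P$ and a fixed $\tau_0>t_0$. They do not depend on $\eta$.

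Put $\rho_i=2^{-i}\rho_0$, $r_i=\eta^{1/3}\rho_i$ and $\ell_i=2\sum_{j<i}r_j^{4/5}$. For small $\eta$ we have $\ell_i\leq C\eta^{16/15}<\eta/2$. We construct pairs $\G_i=(\Phi_i,\psi_i)$ on $\{t<t_0+\eta-\ell_i\}$, trivial outside $Q_{\ell_i}$, such that $\tilde P_{\G_i}$ has defect at most $\rho_i$ and
\begin{equation}\label{induct}
\|\Phi_i-\id\|_{W^{3,\infty}}+\|\psi_i\|_{W^{2,\infty}}\leq N,\qquad\|\Phi_i-\id\|_{L^\infty}+\|\psi_i\|_{L^\infty}\leq\ell_i.
\end{equation}

Start with the trivial pair, and suppose that $\G_i$ is given. Interpolation in \eqref{induct} gives
\begin{equation}\label{interp}
\|\Phi_i-\id\|_{W^{2,\infty}}+\|\psi_i\|_{W^{1,\infty}}\leq C\eta^{1/3}.
\end{equation}
So the composition $u\mapsto\G_i\G_*u$ is a gauge. It satisfies (H) with a constant $C_0$ independent of $i$ and $\eta$. Let $X$ and $\chi$ be given by Proposition~\ref{improve}, and consider the pair
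$$\big(\Phi_i\circ(\id+X),\ \psi_i\circ(\id+X)+\chi\big).$$
It transforms $\tilde P$ into an operator with defect at most $Cr_i$. By \eqref{Xbound} and \eqref{interp}, it satisfies the hypothesis of Lemma~\ref{smooth} for small $\eta$. Let $\G_{i+1}$ be its mollification at scale $Cr_i$.

The first bound in \eqref{induct} holds for $\G_{i+1}$ with the same $N$, and the defect is at most $NCr_i=NC\eta^{1/3}\rho_i$. The pair differs from $\G_i$ by $O(r_i)$ in $L^\infty$. Its support grows, and its domain shrinks, by at most $r_i^{4/5}+Cr_i$. All the requirements at stage $i+1$ thus hold once $\eta$ is small, independently of $i$.

On $\{t<t_0+\eta/2\}$ the pairs $\G_i$ converge uniformly. By \eqref{induct} they converge in $C^2\times C^1$, to a pair $\G_\infty$ that obeys the first bound there. By \eqref{law}, the operator $P'=\tilde P_{\G_\infty}$ has $a'=a$ and $b'=b$.

It remains to show that $c'=c$. The gauge $\G_\infty\G_*$ satisfies (H) for every small $\rho>0$. By Proposition~\ref{range}, $S(t)$ does not enlarge supports. By \eqref{Sglobal}, it is bounded from $\HH^0$ to $\HH^1$. Each entry of its first row is thus a bounded operator on $L^2$ that does not enlarge supports, hence a multiplication operator. It maps $L^2$ into $H^1$, so it is zero. Therefore the solutions of $P$ and $P'$ with the same past coincide. This gives $(c'-c)u=0$ for every solution $u$, and so $c'=c$.

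We have found an exact gauge on $\{t<t_0+\eta/2\}$, contrary to the choice of $t_0$. Hence there is an exact gauge $(\Phi,\psi)$ on $\R^{1+n}$, trivial outside $(0,\infty)\times M$. The map $\Phi$ is injective. It is surjective by \eqref{height}, since it maps slices onto graphs. Undoing the normalizations, we obtain a positive $\kappa\in C^{1,1}_{\rm loc}$ with
$$e^{-\psi}L_{g_2,\A_2,q_2}(e^\psi u)=\kappa\,L_{\Phi^*g_1,\Phi^*\A_1,q_1\circ\Phi}\,u\qquad\text{for all }u.$$
The principal parts give $\Phi^*g_1=\kappa g_2$. Since $\kappa\Delta_{\kappa g}=\Delta_g+\frac{n-1}2(d\log\kappa)\nabla^g$, the lower order terms give the rest of \eqref{concl}. \qed

\subsection{Proof of Theorem~\ref{t2}}

The last identity in \eqref{concl} now reads $\Delta_{g_2}e^\psi=0$. Since $e^\psi=1$ for $t<0$, we get $\psi=0$. The second identity then gives $d\kappa=0$, so $\kappa=1$. If both metrics have the stated form, the lines $x=\text{const}$ are unit speed geodesics for both. The isometry $\Phi$ fixes their past halves, so it is the identity. \qed

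\section{Inversion of the moment equations}\label{algsec}

We prove Proposition~\ref{algebra}. Let $K$ be harmonic of degree $j$, and write $\Delta_\xi=\sa_{kl}\pd_{\xi_k}\pd_{\xi_l}$. Then $\delta K$ is harmonic, and
$$\Delta_\xi\big(\sa(\xi,\pd_z)K\big)=2\delta K,\qquad\Delta_\xi\big(\sa(\xi,\xi)\delta K\big)=2(n+2j-1)\delta K.$$
It follows that
$$\mu K=\sa(\xi,\pd_z)K-\frac{\sa(\xi,\xi)}{n+2j-1}\,\delta K.$$
Applying $\delta$, we find for $j\geq1$
\begin{align*}
\delta\mu K&=\Box K+\sa(\xi,\pd_z)\delta K-\frac{2\sa(\xi,\pd_z)\delta K+\sa(\xi,\xi)\delta^2K}{n+2j-1}\\
&=\Box K+\frac{n+2j-3}{n+2j-1}\,\mu\delta K.
\end{align*}
By induction on $i$, for $1\leq i\leq j$,
\begin{equation}\label{iter}
\delta^i\mu K=i\Big(1-\frac{i-1}{n+2j-1}\Big)\Box\delta^{i-1}K+\Big(1-\frac{2i}{n+2j-1}\Big)\mu\delta^iK.
\end{equation}

For $j\geq m$ take $i=j-m+1$, and denote the two coefficients in \eqref{iter} by $\lambda_j$ and $\lambda_j'$. Then $2\lambda_j\geq j-m+1$ and $0\leq\lambda_j'\leq1$. Define
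$$\alpha_m=1,\qquad\alpha_{j+1}=-\frac{\alpha_j}{2\lambda_j},\qquad\beta_{m-1}=1,\qquad\beta_j=\alpha_{j+1}\lambda_j'\quad(j\geq m).$$
These numbers satisfy the stated bounds. Collecting the terms that contain the same $K_j$, the left side of \eqref{identity} equals
$$2\mu K_{m-1}+\sum_{j=m}^{J-1}\Big(\alpha_j\Box\delta^{j-m}K_j+2\alpha_{j+1}\delta^{j-m+1}\mu K_j\Big)+\alpha_J\Box\delta^{J-m}K_J.$$
By \eqref{iter} and the choice of $\alpha_{j+1}$, the terms with $\Box$ in the sum cancel, and the $j$th summand is $2\beta_j\mu\delta^{j-m+1}K_j$. This is \eqref{identity}. \qed

\end{document}
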